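\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem*{bigtheo}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{hypo}[theo]{Hypothesis}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\tube}{\mathopen{]}Y\mathclose{[}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Per}{Per}
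\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}

\title{Classicality in arbitrary finite slope on unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Shimura variety, overconvergent modular forms, $\mu$-ordinary locus, crystalline periods, theta operators}

\begin{document}

\begin{abstract}
We consider overconvergent cusp forms of regular weight along the $\mu$-ordinary locus of a unitary Shimura variety. We replace the slope bound in the classicality theorem by a weaker condition on crystalline periods. For $\varphi$-regular eigenforms with irreducible Galois representation, this condition is necessary and sufficient for the generalized eigenspace to be classical. In level prime to $p$, and outside an explicit countable set of eigenvalues, such an eigenform is either classical or exact. This extends theorems of Coleman and Breuil--Emerton to all signatures. An example shows that the last statement fails without irreducibility.
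\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

On the modular curve, an overconvergent eigenform of weight $k\geq 2$ and slope less than $k-1$ is classical (\cite{Co1}). The other finite slopes are understood as well (\cite{Co1}, \cite{Ki}, \cite{BE}; see also \cite{Bel}). When the Galois representation is irreducible, either the whole generalized eigenspace of the form is classical, or the form is in the image of $\theta^{k-1}$. The position of a crystalline period in the Hodge filtration decides between the two cases. Our aim is to extend this picture to unitary Shimura varieties.

Let $F$ be a CM field containing an imaginary quadratic field, and $p$ a prime unramified in $F$. Let $X$ be the Shimura variety of a group of unitary similitudes in $n$ variables, with good reduction at $p$. Write $(a_\tau,a_{\bar\tau})$ for the signature at an embedding $\tau$ of $F$. The ordinary locus may be empty, and overconvergent forms are sections defined near the $\mu$-ordinary locus. Each $\tau$ with $0<a_\tau<n$ gives a Hecke operator $U_\tau$ at $p$.

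Let $\kappa$ be a weight, and $\kappa_\tau$ its smallest entry at $\tau$. Bijakowski (\cite{Bi}) proved that an eigenform is classical if the slope of each $U_\tau$ is less than $\kappa_\tau+\kappa_{\bar\tau}-n_\tau$, for an explicit constant $n_\tau\geq a_\tau a_{\bar\tau}$. For cusp forms, Boxer and Pilloni (\cite{BP}, Theorem 1.3.2) improved the bound to
$$m_\tau:=\kappa_\tau+\kappa_{\bar\tau}-(n-1),$$
and they expect this bound to be optimal. To go further, one must use more than the slope.

Suppose that $\kappa$ is regular, that is $m_\tau\geq1$ for these $\tau$. Let $f$ be a cuspidal overconvergent eigenform of finite slope, $S_f$ its generalized eigenspace, and $\rho_f$ its Galois representation. The eigenvalue of $U_\tau$ determines a non-zero space of Frobenius eigenvectors in $D_{cris}(\wedge^{a_\tau}\rho_f)$. We say that $f$ is \emph{non-critical} if, for each $\tau$, no non-zero vector of this space lies deeper than the first step of the Hodge filtration at $\tau$. We say that $f$ is \emph{$\varphi$-regular} if these spaces are lines. The precise definitions are in \ref{critical}.

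\begin{bigtheo}[Theorems \ref{sufficient} and \ref{necessary}]
Let $f$ be a cuspidal overconvergent eigenform of regular weight and of any finite slope.
\begin{enumerate}
\item If $f$ is non-critical, then every form in $S_f$ is classical. In particular $f$ is classical.
\item If $\rho_f$ is irreducible and $f$ is $\varphi$-regular, the converse holds.
\end{enumerate}
\end{bigtheo}

Forms of slopes less than the $m_\tau$ are non-critical (Corollary \ref{small}), so the first part contains the two results above for cusp forms. Non-criticality is compatible with much larger slopes (Remark \ref{large}). The second part says that the hypothesis cannot be weakened.

It remains to describe the critical forms. A form of regular weight is a differential form of top degree with values in a vector bundle with connection, so it makes sense to ask whether it is \emph{exact} near the $\mu$-ordinary locus. If $X$ is compact, this means that it is a sum $\sum\Theta_\tau g_\tau$. Here $\Theta_\tau$ is a differential operator of order $m_\tau$, the analogue of $\theta^{k-1}$, and $g_\tau$ is overconvergent of a reflected weight $s_\tau\cdot\kappa$. We have to set aside the \emph{mixed} eigenforms, for which a certain product of the eigenvalues of the $U_\tau$ is a Weil number of too small a weight (Definition \ref{mixed}). On the modular curve, this is the weight of the $U_p$-eigenvalues of forms which are new at $p$.

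\begin{bigtheo}[Theorem \ref{alternative}]
Let $f$ be as above. Suppose that $f$ has level prime to $p$, is $\varphi$-regular and is not mixed, and that $\rho_f$ is irreducible. Then $f$ is classical or exact. If $X$ is compact, the following are equivalent:
\begin{enumerate}
\item $f$ is non-critical;
\item every form in $S_f$ is classical;
\item the eigenvalues of $f$ occur in none of the weights $s_\tau\cdot\kappa$;
\item $f$ is not of the form $\sum\Theta_\tau g_\tau$.
\end{enumerate}
\end{bigtheo}

One would like every eigenform of regular weight to be classical or exact. This is false: Proposition \ref{counter} gives a counterexample satisfying all our hypotheses except irreducibility. We do not know whether the other three hypotheses can be removed, and we do not treat non-cuspidal forms.

The implication from non-critical to classical is a rather short deduction from higher Coleman theory (\cite{BP}) and the results of \cite{KPX}. It is modelled on an argument of Chenevier for definite unitary groups (\cite{Ch2}). For the converse we show that a critical period forces a one-parameter family through $f$ to be ramified over the weight space. This idea is due to Breuil--Emerton (\cite{BE}) and Bergdall (\cite{Ber}), and the local computation is a variant of the constant weight lemma of \cite{BC}. The closest result we know in higher dimension is due to Hsu (\cite{Hs}), who relates ramification and theta operators for \emph{classical} Hilbert eigenforms. For definite unitary groups, companion forms are constructed in \cite{BHS} under Taylor--Wiles hypotheses; we make no assumption on the residual representation. Finally, the use of rigid cohomology follows Coleman, Johansson (\cite{Jo}) and Tian--Xiao (\cite{TX}). We need no description of the other Newton strata, only the weights of Frobenius.

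Section 1 describes the varieties. Section 2 introduces the forms and the Hecke operators, and constructs the one-parameter family. The first theorem is proved in Section 3 and the second in Section 4. Section 5 contains the counterexample.

\section{Unitary Shimura varieties}

\subsection{The moduli space}

Let $F$ be a CM field with maximal totally real subfield $F_0$, and $p$ a prime unramified in $F$. Let $G$ be the group of similitudes, with rational factor, of a hermitian space of dimension $n\geq2$ over $F$ having a lattice self-dual at $p$. Let $X$ be the Shimura variety of $G$ of principal level $N\geq3$ prime to $p$. It is smooth over the ring of integers of an unramified extension of $\Q_p$, and carries a polarized abelian scheme $A$ with an action of $O_F$. Coefficients lie in a finite extension $K$ of $\Q_p$, which we enlarge freely, and $\val(p)=1$.

\begin{hypo}\label{quadratic}
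The field $F$ contains an imaginary quadratic field.
\end{hypo}

This is only used to quote Theorem \ref{galois}. It can be dropped if one admits the endoscopic classification for unitary groups.

An embedding $\tau:F\to K$ induces a place $v(\tau)$ above $p$; we write $\tau|v$ if $v(\tau)=v$. Put $r_v=[F_v:\Q_p]$. Let $a_\tau$ be the rank of the $\tau$-part $\omega_{A,\tau}$ of the conormal sheaf $\omega_A$, so that $a_\tau+a_{\bar\tau}=n$. Let $\Sigma$ be the set of $\tau$ with $0<a_\tau<n$, which we assume non-empty. Let $d$ be the relative dimension of $X$.

For $v|p$, let $\Lambda_v(A)$ be the Tate module of $A[v^\infty]$. The variety $X_{Iw}$ of Iwahori level $I$ classifies, over the generic fiber of $X$, full flags in the spaces $\Lambda_v(A)/p$, the flags at $v$ and $\bar v$ being orthogonal. A family of bases $(e_{v,1},\dots,e_{v,n})$ of the $\Lambda_v(A)$ is \emph{adapted} if it defines these flags and puts the pairing in a fixed antidiagonal form, with $e_{v,i}$ dual to $e_{\bar v,n+1-i}$.

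Let $\mathsf T\subset G(\Q_p)$ be the group of diagonal isometries. Let $\mathsf T^+$ be the monoid of those whose entries at each $v$ have non-increasing valuations. Let $t_{v,i}\in\mathsf T^+$ be obtained by multiplying $e_{v,1},\dots,e_{v,i}$ by $p$, and then $e_{\bar v,n+1-i},\dots,e_{\bar v,n}$ by $p^{-1}$. This covers both the linear case $v\neq\bar v$ and the unitary case $v=\bar v$. Fix a power $q=p^r\equiv1\pmod N$, with $r$ divisible by all the $r_v$, and put
$$t_\tau=t_{v(\tau),a_\tau},\qquad z=\prod_\tau t_\tau^{\,r/r_{v(\tau)}},\qquad\lambda_{v,i}=\frac{1}{r_v}\#\{\tau|v,\ a_\tau\geq i\}.$$
Since $\lambda_{\bar v,n+1-i}=1-\lambda_{v,i}$, the element $z$ multiplies $e_{v,i}$ by $q^{2\lambda_{v,i}-1}$. Let $L$ be the centralizer of $z$, and $J\supset I$ the parahoric subgroup generated by $I$ and $L(\mathbb Z_p)$. Each $t_\tau$ is central in $L$.

\subsection{The $\mu$-ordinary locus}\label{muord}

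Let $Y$ be the $\mu$-ordinary locus of the special fiber of $X$. It is open and dense; let $\tube$ be its tube. We recall the following facts from \cite{Mo} and \cite{Bi}, section 1.

At a $\mathbb C_p$-point of $\tube$, each $A[v^\infty]$ has a canonical filtration, preserved by quasi-isogenies, whose proper steps have ranks the $a_\tau$ with $\tau\in\Sigma$, $\tau|v$. The graded pieces are isoclinic, of slopes the $\lambda_{v,i}$. On the special fiber the filtration splits, and on the part of slope $\lambda$ the kernel of the $q$-Frobenius is the kernel of $q^\lambda$. The graded pieces have no deformations. Thus a basis compatible with the canonical filtration and the pairing identifies their product with a fixed $p$-divisible group $\mathbb X$. The group $\mathsf T$ acts on $\mathbb X$ by quasi-isogenies. It acts on $\det\omega_{\mathbb X}$ by the character
\begin{equation}\label{xi}
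\xi(t)=\prod_\tau\prod_{i\leq a_\tau}\tau(t[v(\tau),i]),\qquad\text{so that}\qquad\val\xi(t)=\sum_{v,i}r_v\lambda_{v,i}\val t[v,i],
\end{equation}
where $t[v,i]$ is the eigenvalue of $t$ on $e_{v,i}$.

Let $\overline X_{Iw}$ be a toroidal compactification, with boundary $D$. Let $\cY\subset\overline X_{Iw}$ be the $\mu$-ordinary-multiplicative locus, where the flags refine the canonical filtrations. It is the locus attached to $w=1$ in \cite{BP}, section 1.1.

Put $\omega=\det\omega_A$. By \cite{GN}, Theorem 1.1, there is a Hasse invariant with non-vanishing locus $Y$. It is built from the Dieudonn\'e crystal, extends to the minimal compactification, and a power of it lifts to a section $E$ of $\omega^{k_0}$ in characteristic $0$. We will replace $E$ by a power when convenient.

\section{Overconvergent forms and Hecke operators}

\subsection{Weights}

A weight is a family of integers $\kappa=(\kappa_{\tau,1}\geq\dots\geq\kappa_{\tau,a_\tau})_\tau$. The sheaf $\omega^\kappa$ is the tensor product of the corresponding Schur functors of the $\omega_{A,\tau}$. We put $\kappa_\tau=\kappa_{\tau,a_\tau}$, and define $\nu=\nu(\kappa)$ by
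$$\nu_\tau=(\kappa_{\tau,1}-a_{\bar\tau},\dots,\kappa_{\tau,a_\tau}-a_{\bar\tau},\ a_\tau-\kappa_{\bar\tau,a_{\bar\tau}},\dots,a_\tau-\kappa_{\bar\tau,1}).$$
Any family of integers with $\nu_{\bar\tau,i}=-\nu_{\tau,n+1-i}$ is an algebraic character of $\mathsf T$. For such a family we have, and define,
$$\nu(t_{v,i})=p^{\sum_{\tau|v}(\nu_{\tau,1}+\dots+\nu_{\tau,i})},\qquad k_{\tau,i}(\nu):=i-1-\nu_{\tau,i}.$$
The character $\xi$ has $\xi_{\tau,i}=1$ for $i\leq a_\tau$, and $\xi_{\tau,i}=-1$ otherwise. If $\kappa+j$ is the weight of $\omega^\kappa\otimes\omega^j$, then $\nu(\kappa+j)=\nu(\kappa)+j\xi$.

For $\tau\in\Sigma$ and $\nu=\nu(\kappa)$, one has
$$k_{\tau,a_\tau+1}-k_{\tau,a_\tau}=\kappa_\tau+\kappa_{\bar\tau}-(n-1)=m_\tau.$$
The weight is \emph{regular} if all the $m_\tau$ are positive, that is if each sequence $(k_{\tau,i})_i$ is strictly increasing. Let $s_\tau\cdot\kappa$ be obtained by subtracting $m_\tau$ from $\kappa_\tau$ and $\kappa_{\bar\tau}$, and put $s_\tau\cdot\nu=\nu(s_\tau\cdot\kappa)$. This is the dot action of a simple reflection $s_\tau=s_{\bar\tau}$. It exchanges $k_{\tau,a_\tau}$ and $k_{\tau,a_\tau+1}$, and does the same at $\bar\tau$.

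\subsection{Hecke operators}\label{hecke}

For $t\in\mathsf T^+$, let $C_t$ be the correspondence attached to $ItI$. A point of $C_t$ is a $p$-power quasi-isogeny $\psi:A\to A'$ preserving the polarization and the tame level. Identifying the rational Tate modules by $\psi$, we require that $(te_{v,i})$ be adapted for $A'$, for some basis $(e_{v,i})$ adapted for $A$. We put, with no normalizing factor,
$$U_tg(A)=\sum_\psi\psi^*g(A'),\qquad U_\tau=U_{t_\tau}.$$
One has $U_tU_{t'}=U_{tt'}$. The same recipe defines operators $T_{\fl,i}$, $0\leq i\leq n$, for the primes $\fl$ of $F$ which are split over $F_0$ and outside a finite set of bad primes. Let $\HH^p$ be the polynomial $K$-algebra on the $T_{\fl,i}$, and $\HH$ the one on the $T_{\fl,i}$ and all the $U_\tau$.

\begin{rema}\label{split}
Changing $(e_{v,i})$ by a lower unipotent element of $I$ does not change $A'$ or its flags. So if $A$ is a point of good reduction of $\cY$, the basis can be chosen compatible with the canonical filtration. Then $A'$ lies in $\cY$, and $\psi$ induces $t^{-1}$ on $\mathbb X$.
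\end{rema}

The space of overconvergent cusp forms is $S^\dagger_\kappa=\varinjlim H^0(\cU,\omega^\kappa(-D))$, where $\cU$ runs over the strict neighborhoods of $\cY$. A form is \emph{classical} if it extends to a section of $\omega^\kappa$ on $\overline X_{Iw}$. There is a basis of quasi-compact strict neighborhoods stable under all the operators above. On these, $U_z$ is compact, and so is $U_{t_0}$ for $t_0=\prod_{v,i}t_{v,i}$. The finite slope parts do not depend on the neighborhood (\cite{Bi}, section 3.2; \cite{BP}, Theorem 1.2.1).

These two operators have the same finite slope part $S_\kappa^{\dagger,fs}$. Indeed, the double cosets of the positive elements of $L(\Q_p)$ preserve $\cY$, and span an algebra whose localization at $U_z$ is the Iwahori--Hecke algebra of $L$ (\cite{BK}, sections 6 and 7). In the latter, every $U_t$ is invertible. We also see that the idempotent $e_J$ acts on $S^\dagger_\kappa$ and commutes with $\HH$.

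\begin{defi}
An \emph{eigenform} is an eigenvector $f\in S^\dagger_\kappa$ for $\HH$ such that the eigenvalues $\alpha_\tau$ of the $U_\tau$ are non-zero. We denote by $S_f$ its generalized eigenspace, and by $\fm^p\subset\HH^p$ its annihilator.
\end{defi}

By the above, $S_f$ is a finite dimensional subspace of $S_\kappa^{\dagger,fs}$.

\subsection{Higher Coleman theory}

Boxer and Pilloni define finite slope cohomology groups $H^i_w(\kappa)$ and $H^i_w(\kappa,cusp)$, indexed by the Kostant representatives $w$, with $H^0_1(\kappa,cusp)=S_\kappa^{\dagger,fs}$. The representatives of length one are the $s_\tau$, $\tau\in\Sigma$. Let $\overline H^1_\tau(\kappa)$ be the image of $H^1_{s_\tau}(\kappa,cusp)$ in $H^1_{s_\tau}(\kappa)$. Here is what we use from their work.

\begin{theo}[\cite{BP}]\label{BP}
Let $\kappa$ be a weight and $\nu=\nu(\kappa)$.
\begin{enumerate}
\item There is a Hecke equivariant map $S_\kappa^{\dagger,fs}\to\bigoplus_{\tau\in\Sigma}\overline H^1_\tau(\kappa)$ whose kernel consists of classical forms.
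\item A system of eigenvalues for $\HH^p$ and the $U_t$ occurring in $S_\kappa^{\dagger,fs}$ (resp. $\overline H^1_\tau(\kappa)$) defines a point of weight $\nu$ (resp. $s_\tau\cdot\nu$) on a reduced affinoid $Z$ with the following properties. It is finite over a ball in the weight space of $G$, and each irreducible component surjects onto this ball. The $T_{\fl,i}$ are interpolated by power-bounded functions on $Z$, and the operators $\nu'(t)U_t$ in weight $\nu'$ by invertible functions. Outside a nowhere dense Zariski closed subset, the points of sufficiently regular dominant algebraic weight come from cohomological cuspidal automorphic representations $\Pi$ with $\Pi_p^I\neq0$.
\item Fix $c\geq0$. For $j$ large enough, the part of $S^\dagger_{\kappa+j}$ on which $\nu(\kappa+j)(t_0)U_{t_0}$ has slope at most $c$ consists of classical cusp forms.
\end{enumerate}
\end{theo}

The map in (1) is the first differential of the spectral sequence of \cite{BP}, Theorem 1.2.1. The later differentials out of $H^0_1$ vanish, because $H^1_w(\kappa)=0$ when $w$ has length at least $2$. Statement (2) describes the equidimensional eigenvariety of interior cohomology (\cite{BP}, sections 1.4 and 6). Statement (3) is a case of \cite{BP}, Theorem 1.3.2, since a bounded slope is strongly small for large $j$.

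\subsection{A one-parameter family}

We twist by powers of $E$, following Coleman's method (\cite{Co2}).

\begin{lemm}\label{hasse}
For $t\in\mathsf T^+$, the function $\varepsilon_t=\xi(t)^{k_0}\psi^*E/E$ satisfies $|\varepsilon_t-1|<1$ on the part of $C_t$ above $\cY$.
\end{lemm}

\begin{proof}
The locus $Y$ is dense in the $\mu$-ordinary locus of the minimal compactification, so the supremum norm is attained at a point of good reduction. At such a point, choose bases as in Remark \ref{split}. Then $E(A)$ and $E(A')$ are two sections of $(\det\omega_{\mathbb X})^{k_0}$. They have the same non-zero reduction, since the Hasse invariant depends only on the $p$-divisible group. Finally $\psi^*$ is the multiplication by $\xi(t)^{-k_0}$.
\end{proof}

\begin{prop}\label{family}
Let $f$ be an eigenform of weight $\kappa$. There are a closed disc $B$ around $0$, with coordinate $h$, and a finite projective $\cO(B)$-module $\cM$ with an action of $\HH$, such that:
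\begin{enumerate}
\item the generalized eigenspace of $\cM/h\cM$ for the eigenvalues of $f$ is $S_f$;
\item for large integers $h\in B$, the fiber of $\cM$ at $h$ is a space of classical cusp forms of weight $\kappa+k_0h$, on which $U_\tau\in\HH$ acts by $\xi(t_\tau)^{k_0h}U_\tau$;
\item the $\cO(B)$-algebra $\TT\subset\mathrm{End}(\cM)$ generated by $\HH$ is reduced.
\end{enumerate}
\end{prop}

\begin{proof}
On a prime to $p$ correspondence, put $\varepsilon=\psi^*E/E$. There $\psi^*E$ and $E$ are congruent modulo the maximal ideal of $O_K$. Replace $E$ by a $p$-power of itself, and choose a small stable neighborhood $\cU$. By this congruence and Lemma \ref{hasse}, we may assume that $E$ is invertible on $\cU$, and that $|\varepsilon-1|\leq|p|^2$ above $\cU$ for all the $T_{\fl,i}$ and all the $U_{t_{v,i}}$.

Let these operators act on $H^0(\cU,\omega^\kappa(-D))\widehat\otimes K\langle h\rangle$ by the formula $\sum_\psi\varepsilon^h\psi^*g(A')$. For an integer $h\geq0$, multiplication by $E^h$ identifies the twisted operators with $T_{\fl,i}$ and $\xi(t)^{k_0h}U_t$ in weight $\kappa+k_0h$. In particular they commute. The twisted $U_{t_0}$ is compact, since it factors through the same restriction map as $U_{t_0}$. Choose a slope bound exceeding the slopes of $U_{t_0}$ on $S_f$. Over a small disc $B$, Riesz theory (\cite{Co2}, part A) provides the corresponding direct summand $\cM$. This gives (1), and (2) follows from Theorem \ref{BP} (3).

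For (3), it is enough to show that $\HH$ acts semisimply on the fibers at large integers $h$: a nilpotent element of $\TT$ then vanishes on infinitely many fibers. Semisimplicity is clear for $\HH^p$. Let $\Pi$ be a cuspidal representation contributing to the fiber. Up to a factor independent of $h$, $U_t$ is the Bernstein element $\theta_t$ of the Iwahori--Hecke algebra. Let $\chi$ be a character of $\mathsf T$ occurring for the action $t\mapsto\theta_t$ on the part of $\Pi_p^I$ lying in the fiber. The twisted $U_t$ are invertible on $\cM$, so their slopes are bounded on $B$. Hence, for each $t\in\mathsf T$,
$$\val\chi(t)=-k_0h\val\xi(t)+O(1).$$
The sequence $(\lambda_{v,i})_i$ is non-increasing, and it drops wherever the valuations of the entries of $t_\tau$ drop. By (\ref{xi}), we get $\val\xi(t')<\val\xi(t_\tau)$ for every Weyl conjugate $t'\neq t_\tau$ of $t_\tau$. Thus $\chi(t')\neq\chi(t_\tau)$ for large $h$.

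Now $\theta_{t_\tau}$ is a root of the polynomial $\prod_{t'}(x-\theta_{t'})$, where $t'$ runs over all the Weyl conjugates. Its coefficients are central, so on $\Pi_p^I$ it is equal to $\prod_{t'}(x-\chi(t'))$. As $\chi(t_\tau)$ is a simple root, $U_\tau$ is a scalar on the generalized $\chi$-eigenspace.
\end{proof}

\section{A classicality criterion}

\subsection{Galois representations}

Frobenius elements are geometric, the cyclotomic character has Hodge--Tate weight $-1$, and irreducible means absolutely irreducible. A cohomological representation has weight $\nu=\nu(\kappa)$ if, on the unitary group, it has the infinitesimal character of the holomorphic forms of the regular weight $\kappa$. The next theorem combines base change (\cite{Sh}) with \cite{CH} and \cite{BLGGT}.

\begin{theo}\label{galois}
Let $\Pi$ be a discrete automorphic representation of $G$ of tame level $N$, cohomological of weight $\nu$. There is a continuous semisimple representation $\rho_\Pi$ of $\mathrm{Gal}(\overline F/F)$ of dimension $n$, unramified outside a finite set independent of $\Pi$, such that:
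\begin{enumerate}
\item the characteristic polynomial of $\mathrm{Frob}_\fl$ is $\sum_i(-1)^i(\mathrm N\fl)^{i(i-1)/2}T_{\fl,i}(\Pi)x^{n-i}$;
\item $\rho_\Pi$ is de Rham above $p$, with Hodge--Tate weights $k_{\tau,i}(\nu)$ at $\tau$;
\item if $\Pi_p$ is unramified, then $\rho_\Pi$ is crystalline at each $v|p$, and for each eigenvalue $\alpha$ of $U_{t_{v,i}}$ on $\Pi_p^I$, the number $p^{r_vi(i-1)/2}\alpha$ is an eigenvalue of $\varphi^{r_v}$ on $D_{cris}(\wedge^i\rho_\Pi|_{F_v})$.
\end{enumerate}
\end{theo}

\subsection{Crystalline periods}

Suppose given a representation $\rho$ of dimension $n$, non-zero numbers $\alpha_\tau$, and an algebraic character $\nu$, not necessarily dominant. Let $\tau\in\Sigma$, and write $v=v(\tau)$, $a=a_\tau$. For $\tau'|v$, put
$$j_{\tau'}=k_{\tau',1}(\nu)+\dots+k_{\tau',a}(\nu).$$
Define a character $\delta=\delta_\tau(\nu)$ of $F_v^\times$ by
$$\delta(p)=\nu(t_\tau)\alpha_\tau,\qquad\delta(x)=\prod_{\tau'|v}\tau'(x)^{-j_{\tau'}}\quad\text{for }x\in O_{F_v}^\times.$$
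Let $\cR(\delta)$ be the associated $(\varphi,\Gamma)$-module of rank one over the Robba ring. It is crystalline with Hodge--Tate weights $j_{\tau'}$, and $\varphi^{r_v}$ acts on its $D_{cris}$ by $p^{r_va(a-1)/2}\alpha_\tau$. We define
$$\Per_\tau(\nu)=\Hom_{\varphi,\Gamma}\big(\cR(\delta_\tau(\nu)),D_{rig}(\wedge^{a}\rho|_{F_v})\big).$$
Concretely, this is the space of eigenvectors of $\varphi^{r_v}$, for that eigenvalue, in the $\tau$-component of $D_{cris}(\wedge^a\rho|_{F_v})$, whose translate under $\varphi$ in each $\tau'$-component lies in $\Fil^{j_{\tau'}}$.

\begin{lemm}\label{semicont}
Let $\mathcal D$ be a family of $(\varphi,\Gamma)$-modules over a reduced affinoid $Z$. Suppose that $H^0(\mathcal D_y)\neq0$ for a Zariski dense set of points $y$. Then $H^0(\mathcal D_x)\neq0$ for all $x\in Z$. If $H^0(\mathcal D_x)$ is a line, then $H^0(\mathcal D\otimes R)\to H^0(\mathcal D_x)$ is surjective for every artinian quotient $R\neq0$ of $\cO_{Z,x}$.
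\end{lemm}

\begin{proof}
By \cite{KPX}, section 4.4, there is a complex $P^0\to P^1\to P^2$ of finite projective modules which computes the cohomology of $\mathcal D$ after any base change. On a Zariski neighborhood of $x$, we may take it free, with differentials vanishing at $x$. The rank of $P^0$ is then $\dim H^0(\mathcal D_x)$, and it is non-zero by the hypothesis. If it is one, the map $P^0\to P^1$ vanishes at a dense set of points. It is then zero, since $Z$ is reduced.
\end{proof}

\begin{prop}\label{periods}
Let $\kappa$ be any weight. Consider a system of eigenvalues for $\HH^p$ and the $U_t$ which occurs in $S_\kappa^{\dagger,fs}$ (resp. $\overline H^1_\tau(\kappa)$), and put $\nu_0=\nu(\kappa)$ (resp. $s_\tau\cdot\nu(\kappa)$). There is a unique semisimple $\rho$ related to this system as in Theorem \ref{galois} (1). Moreover $\Per_{\tau'}(\nu_0)\neq0$ for all $\tau'\in\Sigma$.
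\end{prop}

\begin{proof}
Uniqueness follows from the Chebotarev density theorem. Let $x\in Z$ be the point given by Theorem \ref{BP} (2). The slopes are bounded on $Z$. So at a cuspidal point of very regular weight, the unramified character defining $\Pi_p$ takes a value of large positive or negative valuation on every coroot. The principal series is then irreducible, and $\Pi_p$ is unramified. These points are Zariski dense in $Z$.

The traces of the $\rho_\Pi$ interpolate to a pseudocharacter on $Z$ (\cite{Ch1}, Proposition 7.1.1), and we let $\rho$ be its specialization at $x$. After replacing $Z$ by an affinoid of a blow-up of a finite cover, the pseudocharacter is the trace of a family of representations $\rho_Z$ (\cite{BC}, Lemma 7.8.11), which is generically semisimple. The characters $\delta_{\tau'}$ interpolate to a character $\delta_Z$: the value at $p$ does by Theorem \ref{BP}, and the restriction to the units is determined by the weight.

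Let $\mathcal D=D_{rig}(\wedge^{a_{\tau'}}\rho_Z)(\delta_Z^{-1})$. At the points above, $H^0(\mathcal D_y)\neq0$ by Theorem \ref{galois}, because in dominant weight the conditions on the filtration are empty. Lemma \ref{semicont} gives $H^0(\mathcal D_x)\neq0$. Since $H^0$ is left exact, this remains true after semisimplifying the fiber of $\rho_Z$ at $x$.
\end{proof}

From now on $f$ is an eigenform of regular weight $\kappa$, and $\nu=\nu(\kappa)$. The proposition attaches to $f$ a representation $\rho_f$, with $\Per_\tau(\nu)\neq0$ for all $\tau\in\Sigma$. Replacing $\nu$ by $s_\tau\cdot\nu$ increases $j_\tau$ by $m_\tau$. It leaves the other $j_{\tau'}$ unchanged, except when $v=\bar v$ and $a_\tau=n/2$, in which case $j_{\bar\tau}$ also increases by $m_\tau$. In all cases $\Per_\tau(s_\tau\cdot\nu)\subset\Per_\tau(\nu)$.

\begin{defi}\label{critical}
The form $f$ is \emph{critical at $\tau\in\Sigma$} if $\Per_\tau(s_\tau\cdot\nu)\neq0$. It is \emph{non-critical} if it is critical at no $\tau\in\Sigma$. It is \emph{$\varphi$-regular} if $\dim\Per_\tau(\nu)=1$ for all $\tau\in\Sigma$.
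\end{defi}

\subsection{Non-critical forms}

\begin{theo}\label{sufficient}
If $f$ is non-critical, then every form in $S_f$ is classical.
\end{theo}

\begin{proof}
Otherwise, by Theorem \ref{BP} (1), the image of $S_f$ in some $\overline H^1_\tau(\kappa)$ is non-zero. This image is finite dimensional and stable under $\HH^p$ and the $U_t$. It therefore contains an eigenvector for these operators, on which $\HH$ acts as on $f$. Proposition \ref{periods} shows that $f$ is critical at $\tau$.
\end{proof}

Put $c_\tau=2$ if $v(\tau)=v(\bar\tau)$ and $a_\tau=n/2$, and $c_\tau=1$ otherwise. In the first case, $U_\tau$ is the square of the operator used in \cite{Bi}, up to normalization and the center. The \emph{slope of $f$ at $\tau$} is $\val(\nu(t_\tau)\alpha_\tau)/c_\tau$.

\begin{coro}\label{small}
Suppose that for each $\tau\in\Sigma$, one of the following holds:
\begin{itemize}
\item the slope of $f$ at $\tau$ is less than $m_\tau$;
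\item it is equal to $m_\tau$, and $\wedge^{a_\tau}\rho_f|_{F_{v(\tau)}}$ has no stable line.
\end{itemize}
Then $f$ is non-critical, and hence classical.
\end{coro}

\begin{proof}
Let $\delta'=\delta_\tau(s_\tau\cdot\nu)$, so that $\val\delta'(p)=\val(\nu(t_\tau)\alpha_\tau)-c_\tau m_\tau$. A non-zero map from $\cR(\delta')$ to an \'etale $(\varphi,\Gamma)$-module forces $\val\delta'(p)\geq0$. If equality holds, $\cR(\delta')$ is \'etale, and the map comes from a map of Galois representations.
\end{proof}

\begin{rema}\label{large}
Take $F_0=\Q$ and $p$ split. Suppose that $\rho_f|_{F_v}$ is a twist of $\mathrm{Sym}^{n-1}V$, where $V$ is irreducible and crystalline, with Hodge--Tate weights $0,m$ and Frobenius slopes $s<m-s$. Suppose that $\alpha_\tau$ corresponds to the largest Frobenius slope of $\wedge^{a_\tau}\rho_f$. Then $m_\tau=m$, while the slope of $f$ is $a_\tau a_{\bar\tau}(m-s)>a_\tau a_{\bar\tau}m_\tau/2$. Yet $f$ is not critical at $\tau$, because two distinct lines of $D_{cris}(V)$ define opposite flags in $\mathrm{Sym}^{n-1}D_{cris}(V)$.
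\end{rema}

\subsection{Critical forms}

The following proposition is the key to both remaining results.

\begin{prop}\label{key}
Suppose that $\rho_f$ is irreducible and de Rham above $p$. Suppose that, for some $\tau\in\Sigma$, the form $f$ is critical at $\tau$ and $\Per_\tau(\nu)$ is a line. Then
$$f\in\fm^pS_f.$$
\end{prop}

\begin{proof}
Write $v=v(\tau)$ and $a=a_\tau$. Let $\cM$ and $\TT$ be as in Proposition \ref{family}. Let $x$ be the point of $\mathrm{Sp}\,\TT$ defined by $f$, and $\TT_x$ its henselian local ring, with maximal ideal $\fm$. Let $\fa\subset\fm$ be the ideal generated by $h$ and $\fm^p$. We will show that
\begin{equation}\label{ramified}
h\in\fa\fm.
\end{equation}

\emph{Step 1: lifting the period.} The algebra $\TT$ is reduced, and finite flat over $\cO(B)$. The points above large integers are therefore Zariski dense, and $\TT$ carries a pseudocharacter as before. Since $\rho_f$ is irreducible, near $x$ this pseudocharacter is the trace of a family $\widetilde\rho$ of irreducible representations (\cite{BC}, Lemma 4.3.7). We may take as neighborhood a connected component of the preimage of a smaller disc, so that these points remain dense. By density, the Sen weights of $\widetilde\rho$ at $\tau$ are the $k_{\tau,i}(\nu)-k_0h\xi_{\tau,i}$.

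The characters $\delta_\tau(\nu+k_0h\xi)$ interpolate to a character $\widetilde\delta$, by Proposition \ref{family} (2), provided $k_0$ is divisible enough. Proposition \ref{periods} applies at the dense set of points above. So Lemma \ref{semicont} applies to $D_{rig}(\wedge^a\widetilde\rho)(\widetilde\delta^{-1})$.

Let $R=\TT_x/\fa\fm$. This ring is artinian, since $h^2\in\fa\fm$. Over $R$, the character $\widetilde\delta$ is the product of $\delta_\tau(\nu)$, an unramified character, and a character $\eta$ with $\eta(p)=1$ and $\eta\equiv1\pmod h$. We view $\eta$ as a Galois character, and put
$$W_R=\wedge^a(\widetilde\rho\otimes R)|_{F_v}\otimes\eta^{-1},\qquad W=W_R/\fm=\wedge^a\rho_f|_{F_v}.$$
A generator of $\Per_\tau(\nu)$ gives a non-zero vector $y\in D_{dR}(W)_\tau$. By Lemma \ref{semicont}, it lifts to a vector $\widetilde y\in D_{dR}(W_R)_\tau$. Let $j$ be the largest integer such that $y\in\Fil^j$. Since $f$ is critical at $\tau$ and $\Per_\tau(\nu)$ is a line, we have
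$$j>k_{\tau,1}+\dots+k_{\tau,a}.$$

\emph{Step 2: proof of (\ref{ramified}).} Let $\mathbf D$ be the $\tau$-component of Fontaine's module $D_{pdR}(W_R)$; see \cite{Fo}, and \cite{BHS}, section 3. It is a free $R$-module, filtered by direct summands, with a nilpotent endomorphism $\mathbf N$ preserving the filtration. The kernel of $\mathbf N$ is $D_{dR}(W_R)_\tau$. Up to a universal sign, $\gr^j\mathbf N$ is the nilpotent part of the Sen operator on its generalized eigenspace of weight $j$.

The integers $k_{\tau,i}$ are distinct, so the Sen operator of $\widetilde\rho\otimes R$ at $\tau$ is diagonalizable. The same then holds for $W_R$, with weights
$$\sum_{i\in Q}k_{\tau,i}+2k_0h\cdot\#\{i\in Q,\ i>a\},\qquad Q\subset\{1,\dots,n\},\quad\#Q=a.$$
The subset $Q=\{1,\dots,a\}$ does not contribute to $\gr^j$. Hence $\gr^j\mathbf N$ is $h$ times an automorphism of $\gr^j\mathbf D$.

Modulo $\fa$, the trace of $\widetilde\rho$ is equal to that of $\rho_f$, by the Chebotarev density theorem. By irreducibility, $\widetilde\rho$ is isomorphic to $\rho_f\otimes R/\fa$ modulo $\fa$. Thus $W_R/\fa$ is de Rham, that is $\mathbf N(\mathbf D)\subset\fa\mathbf D$. It follows that $\mathbf N(\fm\mathbf D)=0$.

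Choose a lift $y'\in\Fil^j\mathbf D$ of $y$. Then $y'-\widetilde y\in\fm\mathbf D$, so $\mathbf N(y')=\mathbf N(\widetilde y)=0$. Therefore $h$ kills the image of $y'$ in the free module $\gr^j\mathbf D$. This image is non-zero modulo $\fm$, so $h=0$ in $R$. This is (\ref{ramified}).

\emph{Step 3: conclusion.} Write $h=\sum u_iu_i'$, with $u_i\in\fa$ and $u_i'\in\fm$. The stalk $\cM_x$ has no $h$-torsion, and $\cM_x/h\cM_x=S_f$. Let $\widetilde f\in\cM_x$ be a lift of $f$. Since $f$ is an eigenform, $u_i'\widetilde f=hg_i$ for some $g_i\in\cM_x$. Then $h\widetilde f=h\sum u_ig_i$, so that $\widetilde f=\sum u_ig_i\in\fa\cM_x$. We conclude by reducing modulo $h$.
\end{proof}

\begin{theo}\label{necessary}
Suppose that $\rho_f$ is irreducible and that $f$ is $\varphi$-regular. If every form in $S_f$ is classical, then $f$ is non-critical.
\end{theo}

\begin{proof}
The forms in $S_f$ are classical cusp forms. If not, the eigenvalues of $f$ would occur in the cuspidal image of a Siegel operator. They would then come from an algebraic Hecke character of some $GL_i$ and a cusp form of regular weight on a unitary group in $n-2i$ variables, and $\rho_f$ would contain a character.

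Consequently $\rho_f$ is de Rham, and $\HH^p$ acts semisimply on $S_f$, that is $\fm^pS_f=0$. If $f$ were critical, Proposition \ref{key} would give $f=0$.
\end{proof}

\section{Case of level prime to $p$}

\subsection{Exact forms}

Let $X_J$ be the variety of level $J$. The canonical filtration defines a section of the finite \'etale map $X_J\to X$ over $\tube$, and this section extends to a strict neighborhood. We say that $f$ has \emph{level prime to $p$} if $e_Jf=f$. Such a form defines a section of $\omega^\kappa$ on the germ $\tube^\dagger$ of $X$ along $\tube$. The condition is empty when $J=I$, for example when $n=2$ and every place above $p$ is induced by some $\tau\in\Sigma$.

Let $\cH=H^1_{dR}(A/X)$, and let $(\mathcal V,\nabla)$ be the vector bundle with connection of highest weight $\nu$. It is a direct summand of $\cH^{\otimes b}$ for some $b\geq0$. By the Kodaira--Spencer isomorphism, $\omega^\kappa$ is the last step of the Hodge filtration of $\mathcal V\otimes\Omega^d$. Our Hecke correspondences preserve the polarization, so these identifications are equivariant without any twist. We get an $\HH$-equivariant map
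$$cl:e_JS^\dagger_\kappa\longrightarrow H^d_{dR}(\tube^\dagger,\mathcal V)\subset H^d_{dR}(\tube^\dagger,\cH^{\otimes b}).$$
A form is \emph{exact} if it is in the kernel of $cl$.

The de Rham complex of $\mathcal V$ is quasi-isomorphic to the dual BGG complex (\cite{Fa}, \cite{LP}). The last differential of this complex is the sum, over the pairs $\{\tau,\bar\tau\}\subset\Sigma$, of Hecke equivariant operators
$$\Theta_\tau:\omega^{s_\tau\cdot\kappa}\longrightarrow\omega^\kappa.$$
If $X$ is compact, then $\omega$ is ample, and $\tube$ has a basis of affinoid strict neighborhoods. In that case, a form is exact if and only if it is a sum $\sum\Theta_\tau g_\tau$ with $g_\tau\in S^\dagger_{s_\tau\cdot\kappa}$.

\subsection{Frobenius}

Let $C$ be the part of the correspondence attached to $JzJ$ which lies above the canonical section. By Remark \ref{split}, we have two \'etale maps $p_1,p_2:C\to\tube$, sending $\psi:A\to A'$ to $A$ and $A'$.

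\begin{lemm}\label{frob}
The map $p_2$ is an isomorphism, and $\phi=p_1p_2^{-1}$ extends to $\tube^\dagger$. The map $\phi$ lifts the $q^2$-Frobenius of $Y$, and $q\psi^{-1}:A'\to A$ is an isogeny lifting the relative $q^2$-Frobenius.
\end{lemm}

\begin{proof}
Choose bases as in Remark \ref{split}. We find
$$\Lambda_v(A)=\sum_\lambda q^{1-2\lambda}\Lambda_v^{\geq\lambda}(A'),$$
where $\Lambda_v^{\geq\lambda}$ is the step of the canonical filtration with slopes at least $\lambda$. So $A'$ determines $A$. Conversely, this formula defines a point of $C$ for every $A'$. Thus $p_2$ is bijective on $\mathbb C_p$-points, and is an isomorphism. It is the restriction of a finite \'etale map, so its inverse extends to a strict neighborhood.

On the graded piece of slope $\lambda$, the map $q\psi^{-1}$ is the multiplication by $q^{2\lambda}$. It is therefore an isogeny, and on the special fiber its kernel is that of the $q^2$-Frobenius (section \ref{muord}). It multiplies the polarization by $q^2$, and it respects the level structure because $q\equiv1\pmod N$. Hence $\phi$ reduces to the $q^2$-Frobenius on geometric points. This is enough, as $Y$ is reduced.
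\end{proof}

\begin{defi}\label{mixed}
Let $\gamma=\prod_\tau\alpha_\tau^{\,r/r_{v(\tau)}}$ be the eigenvalue of $U_z$ on $f$. The form $f$ is \emph{mixed} if $\gamma$ is algebraic and there is an integer $i<d$ such that all the complex conjugates of $\gamma$ have absolute value $q^i$.
\end{defi}

Only countably many values of $\gamma$ are concerned. If the eigenvalues of $f$ come from a representation $\Pi$ with $\Pi_p$ unramified and tempered, then $|\gamma|=q^d$, and $f$ is not mixed.

\begin{prop}\label{semisimple}
Suppose that $f$ is not mixed. Then $\fm^p$ kills $cl(e_JS_f)$. If this space is non-zero, the eigenvalues of $\HH^p$ on $f$ are those of a cohomological discrete automorphic representation, and $\rho_f$ is de Rham.
\end{prop}

\begin{proof}
Let $\mathcal A$ be the $b$-fold fiber product of $A$ over $X$. It has a smooth proper compactification $\overline{\mathcal A}$ over the base ring (\cite{La}, Theorem 2.15). Let $\mathcal A_Y$ be the part of its special fiber above $Y$. The space
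$$H=H^d_{dR}(\tube^\dagger,\cH^{\otimes b})$$
is the direct summand of $H^{d+b}_{rig}(\mathcal A_Y)$ on which the endomorphisms $[n_1]\times\dots\times[n_b]$ act by $n_1\cdots n_b$. In particular it is finite dimensional.

Let $\phi^*$ be the endomorphism of $H$ defined by $\phi$ and $\psi^{-1}$. By Lemma \ref{frob}, the $q^2$-Frobenius acts on $H$ by $q^b\phi^*$. By the definition of $U_z$, we have $U_z\phi^*=\deg\phi=q^{2d}$. The Frobenius is therefore equal to $q^{2d+b}U_z^{-1}$.

Let $H_\gamma\subset H$ be the generalized $\gamma$-eigenspace of $U_z$. It contains $cl(e_JS_f)$, and we may assume that it is non-zero. Recall that the rigid cohomology in degree $i$ of a smooth variety over a finite field, possibly with supports in a closed subset, is mixed with integer weights at least $i$ (\cite{Chi}, section 2). So $q^{2d+b}/\gamma$ is a $q^2$-Weil number of some weight $w\geq d+b$, and the conjugates of $\gamma$ have absolute value $q^{2d+b-w}$. Since $f$ is not mixed, $w=d+b$.

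The rigid cohomology of the special fiber of $\overline{\mathcal A}$ is the de Rham cohomology of its generic fiber. The cokernel of
$$H^{d+b}_{dR}(\overline{\mathcal A}_K)\longrightarrow H^{d+b}_{rig}(\mathcal A_Y)$$
embeds in a cohomology group with supports of degree $d+b+1$. Its weights are thus greater than $d+b$, and $H_\gamma$ lies in the image. This map factors through $H^{d+b}_{dR}(\mathcal A_K)$. Projecting to our summand, we see that $H_\gamma$ is contained in the image of the lowest weight part $H_0$ of $H^d_{dR}(X_K,\cH^{\otimes b})$.

The restriction map $H_0\to H$ is $\HH^p$-equivariant. Over $\mathbb C$, the space $H_0$ is the image of the intersection cohomology of the minimal compactification. By \cite{Lo} or \cite{SS}, and \cite{BoC}, the latter is a direct sum of contributions of cohomological discrete automorphic representations. So $\HH^p$ acts semisimply on $H_\gamma$, through the eigenvalues of such representations. We conclude by Theorem \ref{galois}.
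\end{proof}

\subsection{The alternative}

\begin{theo}\label{alternative}
Let $f$ be an eigenform of regular weight $\kappa$ and of level prime to $p$. Suppose that $f$ is $\varphi$-regular and not mixed, and that $\rho_f$ is irreducible. If $f$ is not exact, then it is non-critical, and hence classical. If $X$ is compact, the following are equivalent:
\begin{enumerate}
\item $f$ is non-critical;
\item every form in $S_f$ is classical;
\item the eigenvalues of $f$ do not occur in $S^\dagger_{s_\tau\cdot\kappa}$ for any $\tau\in\Sigma$;
\item $f$ is not a sum $\sum\Theta_\tau g_\tau$ with $g_\tau\in S^\dagger_{s_\tau\cdot\kappa}$.
\end{enumerate}
\end{theo}

\begin{proof}
Suppose that $cl(f)\neq0$. By Proposition \ref{semisimple}, $\rho_f$ is de Rham. If $f$ were critical, Proposition \ref{key} would give $f=e_Jf\in\fm^pe_JS_f$. Proposition \ref{semisimple} would then give $cl(f)=0$. So $f$ is non-critical, and it is classical by Theorem \ref{sufficient}.

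Now let $X$ be compact. We have just proved that (4) implies (1). The equivalence of (1) and (2) is given by Theorems \ref{sufficient} and \ref{necessary}. Proposition \ref{periods}, applied in weight $s_\tau\cdot\kappa$, shows that (1) implies (3). Finally, suppose that $f=\sum\Theta_\tau g_\tau$. The $\Theta_\tau$ commute with $\HH$, so they respect the slope decompositions for $U_z$. We may thus replace each $g_\tau$ by its component in the generalized eigenspace for the eigenvalues of $f$. One of these components is non-zero. Hence (3) implies (4).
\end{proof}

\section{Case of a reducible Galois representation}

We end by showing that irreducibility cannot be omitted from Theorem \ref{alternative}. The reason is endoscopy, as in the examples for $SL_2$ of Ludwig (\cite{Lu}) and Johansson--Ludwig (\cite{JL}), which we adapt.

\begin{prop}\label{counter}
Let $F$ be imaginary quadratic, $p\geq5$ split in $F$, and $G$ the quasi-split group $GU(1,1)$. For a suitable level and a suitable regular weight, there is an eigenform of level prime to $p$, which is $\varphi$-regular and not mixed, and is neither classical nor exact.
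\end{prop}

\begin{proof}
We have $G=(GL_2\times\mathrm{Res}_{F/\Q}\mathbb G_m)/\mathbb G_m$ and $J=I$. An overconvergent cusp form on the modular curve, with a fixed nebentypus, defines a form on $G$ once we extend its central character to an algebraic Hecke character of $F$ unramified at $p$. The result is an eigenform if the initial form is an eigenvector, of finite slope, for $U_p$ and for the $T_\ell$ with $\ell$ a good prime split in $F$. We work on the modular curve, and eigenvalues refer to these operators.

Let $\epsilon$ be the quadratic character of $F$, and $\mathbf g$ a Hida family with complex multiplication by $F$. Let $M$ be a multiple, prime to $p$, of its tame level. We use the tame level $\Gamma_1(M)\cap\Gamma_0(M^2)$. Let $e^-$ be the projector which keeps the Fourier coefficients of index $i$ with $(i,M)=1$ and $\epsilon(i)=-1$. It is a combination of twists by characters modulo $M$. So it acts on classical forms, overconvergent forms and families. It commutes with $\theta$ and with our operators.

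A classical eigenform with the same eigenvalues as a form with complex multiplication by $F$ has the same Galois representation. Hence these eigenvalues do not occur in the classical forms in the image of $e^-$. The set of weights at which the eigenvalues of $\mathbf g$ occur in the $e^-$-part of the ordinary $\Lambda$-adic forms is Zariski closed. By Hida's control theorem it contains no classical weight, so it is finite. Choose $k\geq3$ such that $2-k$ is a weight of $\mathbf g$ outside this set.

The form $g=\theta^{k-1}\mathbf g_{2-k}$ is the stabilization of slope $k-1$ of a classical form of weight $k$ with complex multiplication (compare \cite{Co1}, Proposition 7.1). A Coleman family through $g$ has classical members of large weights $k'$ and of slope $k-1\notin\{0,k'-1\}$. These do not have complex multiplication by $F$, so their eigenvalues occur in the image of $e^-$. By specialization, there is an overconvergent cusp form $f=e^-f$ of weight $k$ which is an eigenvector with the eigenvalues of $g$.

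By the above, $f$ is not classical. It is $\varphi$-regular, since the two Frobenius slopes $0$ and $k-1$ differ. It is not mixed, since $g$ comes from a representation which is unramified and tempered at $p$. Suppose that it is exact, so that $f=\theta^{k-1}g_0$ on $\tube^\dagger$. Laurent expansions show that $g_0$ extends to the residue discs of the cusps. As $\theta^{k-1}$ is injective, $g_0=e^-g_0$ is an ordinary form with the eigenvalues of $\mathbf g_{2-k}$. This contradicts the choice of $k$.
\end{proof}

\end{document}
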